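\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem*{thmone}{Theorem 1}
\newtheorem*{corzero}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb C}
\newcommand{\pp}{\mathbb P}
\newcommand{\aff}{\mathbb A}
\newcommand{\scrm}{\mathscr M}
\newcommand{\scrd}{\mathscr D}
\newcommand{\scre}{\mathscr E}
\newcommand{\scrh}{\mathscr H}
\newcommand{\scrl}{\mathscr L}
\newcommand{\scrn}{\mathscr N}
\newcommand{\scro}{\mathscr O}
\newcommand{\scrq}{\mathscr Q}
\newcommand{\scrw}{\mathscr W}
\newcommand{\pr}{\mathsf{pr}}
\newcommand{\sym}{\mathsf{Sym}}
\newcommand{\Def}{\mathsf{Def}}

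\begin{document}

\title{The Severi problem for ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex ruled surface, not necessarily minimal, over a curve of any genus. We prove that the components of the locus of irreducible nodal curves on $X$ of given genus and homology class are distinguished by the induced coverings of the base, provided the class lies in a cone around the class of the fiber which depends only on $X$. There is no restriction on the genus or on the number of nodes.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Severi asserted that the irreducible nodal plane curves of given degree and genus form an irreducible family, and Harris \cite{Ha} proved it. Shevchishin \cite{Sh} and Tyomkin \cite{Ty} extended the theorem to Hirzebruch surfaces. Christ, He and Tyomkin \cite{CHT} proved it for a large class of toric surfaces in any characteristic, while Lang and Tyomkin \cite{LT} found toric surfaces on which it fails. Testa \cite{Te} treated rational curves on del Pezzo surfaces.

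In \cite[\S2.1]{Sh} Shevchishin asks for a description of the components on an arbitrary ruled surface. The cohomological criteria of \cite{GLS,Ke} apply to many such surfaces, but they bound the number of nodes. Bujokas \cite{Bu} describes the components on the product of $\pp^1$ and an elliptic curve in a restricted range of degrees. In this paper we treat every ruled surface and every number of nodes, for all classes in an open cone.

Let $X$ be a smooth complex projective surface with a ruling $\pr:X\to Y$ over a curve of genus $h$. Singular fibers of any kind are allowed. Let $F$ be the class of a fiber, and let $\beta\in H_2(X,\mathbb Z)$ have degree $d=\beta\cdot F\geq1$. Denote by $\scrm(X,\beta,g)$ the locus of irreducible nodal curves of class $\beta$ and geometric genus $g$.

Suppose that $-K_X\cdot\beta\geq4$, and let $C$ be the normalization of a general member of a component of $\scrm(X,\beta,g)$. Then $C$ is transversal to the supports of the singular fibers. Elsewhere the covering $C\to Y$ has
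\[
b=2g-2-d(2h-2)-\sum\nolimits_E(m_E-1)\,\beta\cdot E
\]
simple branch points, where $E$ runs over the components of the fibers and $m_E$ is the multiplicity of $E$. We attach two invariants to $C$.
\begin{itemize}
\item The curve defines a section of the normalization of $X\times_YC$. The \emph{decorated covering} of $C$ is the covering $C\to Y$ together with the list of components of fibers met by this section. The decorated coverings form a finite unramified cover of a Hurwitz space.
\item Let $C\to Y'\to Y$ be the largest intermediate covering unramified outside the singular fibers. The curve lifts to the minimal resolution $X'$ of the normalization of $X\times_YY'$, where it has a class $\beta'$. The pair $(Y',\beta')$, up to isomorphism over $Y$, is the \emph{type} of the component. If all fibers are reduced, then $Y'\to Y$ is the unramified covering defined by the image of $\pi_1(C)$.
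\end{itemize}

\begin{thmone}
For every ruled surface $X$ there is a constant $c(X)$ such that the following holds for every $g$ and every class $\beta$ with
\begin{equation}\label{cone}
-K_X\cdot\beta\;\geq\;c(X)\;\beta\cdot F\;>\;0 .
\end{equation}
\begin{enumerate}
\item[(i)] Two components of $\scrm(X,\beta,g)$ coincide if and only if their decorated coverings are deformation equivalent.
\item[(ii)] If all fibers of $X$ are reduced, or if $b\geq2d$, then there is at most one component of each type.
\end{enumerate}
\end{thmone}

On Hirzebruch surfaces no condition on $\beta$ is needed \cite{Sh,Ty}. In general \eqref{cone} cannot be dropped, and its linear growth in $\beta\cdot F$ cannot be lowered, see Example~\ref{kite}. We do not determine the best constant. In particular, we leave open whether $-K_X\cdot\beta\geq4$ is enough on a minimal ruled surface.

Most of the paper is devoted to the following degeneration statement.

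\begin{thm}\label{main}
There are constants $c(X)$ and $c'(X)$ such that, if \eqref{cone} holds and $g>c'(X)\,d$, then the closure of every component of $\scrm(X,\beta,g)$ contains a component of $\scrm(X,\beta,g-1)$.
\end{thm}

The difficulty is that a degenerate curve on $X$ can have components which move in families of excessive dimension. We therefore make no attempt to describe all degenerations. We regard curves on $X$ as curves on $\pp^1\times\pp^1$ with prescribed branches, and proceed in three steps. A purity theorem for the geometric genus (Proposition~\ref{purity}) gives a limit curve which contains many fibers. An estimate for limits of conormal vectors (Lemma~\ref{conormal}) shows that most of these fibers split off before anything else degenerates. Finally, the fibers are used to remove the obstructions to a collision of two branch points (Lemma~\ref{open}).

The toric action and the concentration of branch points come from \cite{Sh}; see also \cite[\S2]{LLS}. The proof of purity adapts the method of Diaz \cite{Di} and Looijenga \cite{Lo}. Removing obstructions by attaching fibers is the device of Graber, Harris and Starr \cite{GHS}. The final monodromy argument follows \cite{Ha}.

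In the two basic cases the answer is explicit.

\begin{corzero}
Suppose that \eqref{cone} holds.
\begin{enumerate}
\item[(i)] If $h=0$ and all fibers are reduced, then $\scrm(X,\beta,g)$ is irreducible or empty. This applies to the blow-up of a Hirzebruch surface at distinct points in arbitrary position.
\item[(ii)] Let the ruling be minimal and $h\geq1$. For $b>0$ the components of $\scrm(X,\beta,g)$ correspond bijectively to the isomorphism classes of connected unramified coverings of $Y$ whose degree $n$ divides $d$ and satisfies $b\leq(\frac1n-\frac1d)\,\beta^2$. For $b=0$ they correspond to those of degree $d$.
\end{enumerate}
\end{corzero}

\section{Degenerations of curves with prescribed branches}

\subsection{Moduli spaces of curves with prescribed branches}
In this section the surface is $\pp^1\times\pp^1$, with coordinates $(z,w)$ and canonical class $K$. A \emph{fiber} is a curve $z=\mathrm{const}$, and $F_\infty$ is the fiber $z=\infty$. A curve has bidegree $(d,f)$ if $z$ has degree $d$ and $w$ has degree $f$ on it. Pull-backs of line bundles to curves are denoted by the same letters.

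\begin{defi}
A \emph{branch datum} $\scrd$ of degree $d$ is a finite collection of numbers $\zeta_i\in\cc$, integers $\mu_i\geq1$ and $l_i\geq0$, and jets $\psi_i\in\cc[t]/(t^{l_i})$. The $\zeta_i$ are called \emph{special values}. We require that $\sum_{\zeta_i=\zeta}\mu_i=d$ for every special value $\zeta$, and that $0$ and $1$ are special.

The space $M(f,g,\scrd)$ parameterizes smooth connected curves $C$ of genus $g$ with a map $u=(z,w)$ of bidegree $(d,f)$ which is birational onto its image, together with distinct points $p_i$ and local parameters $t_i$ at $p_i$ such that
\[
z=\zeta_i+t_i^{\mu_i},\qquad w\equiv\psi_i(t_i)\bmod t_i^{l_i}.
\]
\end{defi}

Put $Z=\sum(l_i+\mu_i-1)p_i$ and $s=\deg Z$, and fix an integer $N\geq\sum(l_i+\mu_i)$. In particular $d,s\leq N$. The symbol $O(N)$ denotes a quantity bounded by an absolute constant times $N$, \emph{uniformly in $f$ and $g$}.

The coverings $(C,z)$ form a smooth space of dimension $2g-2+2d-\sum(\mu_i-1)$. Hence every component of $M(f,g,\scrd)$ has dimension at least
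\begin{equation}\label{vdim}
2d+2f+g-1-s .
\end{equation}
Let $R$ be the ramification divisor of $u$ outside the points $p_i$. A first order deformation gives a section $\delta w\,dz-\delta z\,dw$ of
\[
\scrn=\omega_C(-K-Z-R),
\]
and the obstructions lie in $H^1(\scrn)$. The next lemma is the usual argument of Arbarello and Cornalba \cite{AC}.

\begin{lem}\label{general}
Let $2d+2f\geq s+4$. Then $M(f,g,\scrd)$ has pure dimension \eqref{vdim} and is smooth where $R=0$. A general member of each component has $R=0$ and is transversal to $F_\infty$. Outside the special fibers it is nodal, and $z$ has simple critical points with distinct values.
\end{lem}

\begin{proof}
A member is determined by its image up to finitely many choices. So at a general point the tangent space of a reduced component injects into $H^0(\scrn)$. Then $h^0(\scrn)>g$, the bundle $\scrn$ is non-special, and Riemann--Roch gives $R=0$. If $R=0$, then $\deg\scrn\geq2g+2$. Thus $H^1(\scrn)=0$ and every subscheme of length $3$ imposes independent conditions on $H^0(\scrn)$. A persistent triple point, tangency of branches, tangency to $F_\infty$, or flex or bitangent fiber would contradict this.
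\end{proof}

We also use \emph{quasi-maps}. Here $w$ is replaced by a line bundle $L$ of degree $f$ with sections $(w_0,w_1)\neq0$ such that $w_1\equiv\psi_iw_0\bmod t_i^{l_i}$. Let $V$ be a component of $M(f,g,\scrd)$ as in the lemma, let $u\in V$ have $R=0$, and let $B$ be any effective divisor of degree $n$ on $C$. Multiplying $w_0$ and $w_1$ by the canonical section $1_B$ of $\scro(B)$, we get a quasi-map $u\cdot1_B$ of degree $f+n$. Its image is $u(C)$ together with the fibers through $B$.

Modulo torsion, the cokernel of $\scro\to L(B)^{\oplus2}$ is $w^*T_{\pp^1}(B)$. So the obstruction space of $u\cdot1_B$ is a quotient of $H^1(\scrn)=0$, and \emph{$u\cdot1_B$ is a smooth point of the space of quasi-maps}. All these points lie on one component. Its general point has no base points, as one sees by attaching $n$ general fibers to $C$ and smoothing the nodes. It therefore defines a component
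\[
V^{+n}\subset M(f+n,g,\scrd).
\]
Clearly $(V^{+n})^{+n'}=V^{+(n+n')}$.

\begin{defi}
A component $V$ \emph{degenerates} if it contains a sequence with the following two properties. The coverings $(C,z)$ converge to a finite covering by an irreducible curve with exactly one node, which does not lie over a special value. The images converge to a curve whose horizontal part is reduced, of bidegree $(d,f')$ with $f'\geq N$.
\end{defi}

If $V$ degenerates, so does $V^{+n}$.

\begin{lem}\label{deg}
If $V$ degenerates, then a general member of some component of $M(f,g-1,\scrd)$, glued at one of its nodes, is a limit of members of $V$.
\end{lem}

\begin{proof}
Take the closure of $V$ in the product of the linear system and the space of coverings with at most one node. The node persists on a divisor through the given limit. Suppose that the curve at a general point of this divisor contains $v$ fibers, counted with multiplicity. Its horizontal part belongs to $M(f-v,g-1,\scrd')$, where $\scrd'$ is obtained by lowering each $l_i$ by at most the number of fibers which bubble off at $p_i$. These fibers are fixed, and each of the others contributes one parameter. The node lies on one of the fibers or at a singular point of the horizontal part. By Lemma~\ref{general} the divisor has dimension at most $\dim V-1-v$. Hence $v=0$, and the divisor dominates a component of $M(f,g-1,\scrd)$.
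\end{proof}

\subsection{Cones of curves and purity of the genus}
Fix distinct $c_1,\dots,c_d\in\cc$. Let $\aff$ be the affine space of polynomials of degree $d$ in $w$ of the form
\[
P=z^f\prod(w-c_i)+(\text{terms of lower degree in }z).
\]
The corresponding curves meet $F_\infty$ transversally at $d$ fixed points. So their horizontal parts are reduced. Put $A=-K-F_\infty$. This ample class has degree $d+2f$ on a curve of bidegree $(d,f)$.

Let $\widetilde C_P$ be the normalization of the horizontal part of $P$. Let $2\rho(P)$ be the degree of the ramification divisor of $z$ on $\widetilde C_P$, and let $v(P)$ be the number of fibers in $P$, counted with multiplicity. Put
\[
\nu(P)=\rho(P)+f-v(P).
\]
An irreducible curve of genus $g$ has $\nu=\nu_0:=g-1+d+f$, and $\nu(P)=0$ means that $P=\prod(w-c_i)\prod(z-\eta_j)$.

If $a_0(z)$ is the coefficient of $w^d$, then $(z,a_0w)$ maps $\widetilde C_P$ onto a reduced curve with a monic equation. Its discriminant has constant degree, equal to $2\rho(P)+2\delta$, where $\delta$ is the total $\delta$-invariant of the affine part. Thus $\rho$, like $\nu$, is lower semicontinuous. The drop of $\rho$ is computed locally. Take small discs $\Delta$ around the roots of the discriminant at $P$, and let $P'$ be close to $P$. Let $U$ run over the connected components of the preimages of the discs in $\widetilde C_{P'}$, and let $U$ have genus $\gamma_U$ and $a_U$ boundary circles. By Riemann--Hurwitz,
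\begin{equation}\label{drop}
\rho(P')-\rho(P)=\sum\nolimits_U(\gamma_U+a_U-1).
\end{equation}
So we may speak of the drop of $\rho$, or of $\nu$, at a given fiber.

\begin{lem}\label{dim}
Let $P$ be a general point of an irreducible analytic family $T\subset\aff$. Choose $k\geq0$ fibers. Let $R'$ be the divisor on $\widetilde C_P$ which equals the ramification divisor of $z$ over these fibers and that of $(z,w)$ elsewhere. Then
\[
\dim T\leq f+\nu(P)+k-\tfrac12\deg R' .
\]
\end{lem}

\begin{proof}
The vertical part depends on at most $v(P)$ parameters. The tangent space to the family of horizontal parts injects into $H^0(\widetilde C_P,\omega(A))$, which has dimension $f+\nu(P)-v(P)$. After imposing at most $k$ conditions, the critical values at the chosen fibers are stationary, and then the sections vanish on $R'$.

It remains to see that on each connected component, of genus $g'$, the divisor $R'$ imposes at least $\frac12\deg R'$ conditions. This is clear if $\omega(A-R')$ is non-special. If it is special and effective, then $g'\geq1$, so $\deg A\geq2$, and we use Clifford's theorem. If it has no sections, we use $\deg R'\leq2g'-2+2\deg z\leq2h^0(\omega(A))$.
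\end{proof}

The following inequality goes in the opposite direction, and it holds for \emph{every} family. For irreducible $W$ we write $\rho(W)$ and $\nu(W)$ for the generic values.

\begin{prop}\label{purity}
Let $W\subset\aff\times\cc$ be an irreducible subvariety, and let $W'$ be a component of the locus $\{\rho<\rho(W)\}$ in $W$. Then $W'$ has codimension at most $\rho(W)-\rho(W')$.
\end{prop}

\begin{proof}
Let $c$ be the codimension. We may assume $c\geq2$. Take a transversal slice at a general point of $W'$ and normalize one of its branches. We obtain a normal germ $(T,0)$ of dimension $c$ with $\rho=\rho(W)$ on $T^*=T\setminus0$. Over $T^*$ the curves have a simultaneous normalization, since $\delta$ is constant and the base is normal \cite{CL}. By \eqref{drop} there is a piece $U$ of genus $\gamma$ with $a$ boundary circles such that $\gamma+a-1\geq1$. It suffices to show that $c\leq\max(\gamma,1)$.

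Roots of $z-\zeta$, where $\zeta$ is the center of $\Delta$, are coordinates near the boundary circles. Use them to close up $U$ by $a$ fixed discs. We get a family of smooth compact curves $\widehat C_t$ of genus $\gamma$, $t\in T^*$. Let $p$ be the center of the first disc. This disc and the corresponding branch of the limit curve form a sphere $\widehat C_0$, with a point $o$ over $\zeta$. Every compact subset of $\widehat C_0\setminus o$ embeds in $\widehat C_t$ for small $t$.

Suppose that $(T_1,0)$ is a normal germ of dimension at least $2$ with a finite map to $T$. Suppose also that $y_t$, $t\in T_1^*$, is a holomorphic family of functions on $\widehat C_t$ whose only pole is $p$, of order $e$ and with leading coefficient $1$. By Hartogs' theorem the $y_t$ converge on $\widehat C_0\setminus o$ to a function $y_0$. By the maximum principle $y_0$ is bounded near $o$, so it has degree $e$. Let $D$ be an arbitrarily small disc around $y_0(o)$. Since the degrees agree, for small $t$
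\begin{equation}\label{outside}
y_t^{-1}(\pp^1\setminus D)\ \text{ is a small deformation of }\ y_0^{-1}(\pp^1\setminus D).
\end{equation}

Let $\gamma=0$, so that $a\geq2$. Take $T_1=T$, $e=1$, and $y_t$ without constant term at $p$. For two distinct points $p',p''$ of the second disc, the function $y_t(p')-y_t(p'')$ has no zeros on $T^*$. It tends to $0$ by \eqref{outside}. This is impossible for $c\geq2$.

Let $\gamma\geq1$. We claim that in the above situation
\begin{equation}\label{diaz}
\dim T_1\leq e-1 .
\end{equation}
After a finite base change, the critical values of $y_t$ in $D$, listed with multiplicity, are holomorphic functions $b_1,\dots,b_r$ on $T_1$ which agree at $0$. At a point of $T_1^*$ no $e$ of them coincide, because $y_t$ has degree $e$. Nor do all of them coincide: otherwise $y_t^{-1}(D)$ would be a union of discs, and \eqref{outside} would give $\gamma=0$. So the equations $b_1=\dots=b_{\min(r,e)}$ define the point $0$, which proves \eqref{diaz}.

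Suppose now that $c\geq\gamma+1$. Consider the pairs $(t,y)$, where $y$ is a non-constant function on $\widehat C_t$ whose only pole is $p$, of order at most $\gamma+1$, taken up to affine transformations. They form an analytic subset of $T^*\times\pp^\gamma$ which maps onto $T^*$ and is locally defined by $\gamma$ equations. Hence there is a smallest $e\leq\gamma+1$ with the following property: after shrinking $T$, this set contains a closed irreducible subset $G$ of dimension at least $e$ which accumulates over $0$ and on which the pole has order at most $e$. Since $\gamma\geq1$, we have $e\geq2$.

The locus in $G$ where the order is less than $e$ has dimension at least $e-1$ everywhere, and its fibers over $T^*$ have dimension at most $e-2$. So its image has no isolated points, and has finitely many components near $0$ by the Remmert--Stein theorem. By minimality of $e$ it is empty near $0$. Thus $y$ can be normalized on $G$ to have leading coefficient $1$ and no constant term. The fibers of $G\to T^*$ are then compact and affine, hence finite. The symmetric functions of the polar coefficients of $y$ extend over $0$ on the normalization of the image, by Hartogs' theorem. So $G$ extends to a finite space over $T$. A branch $T_1$ of its normalization contradicts \eqref{diaz}.
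\end{proof}

The scaling $z\mapsto\lambda z$ acts on $\aff$ with positive weights. We let it act on the factor $\cc$ with weight $1$. A closed invariant subvariety of $\aff\times\cc$ is called a \emph{cone}. Every non-empty cone contains the \emph{vertex} $(z^f\prod(w-c_i),0)$, where $\nu=0$.

\begin{corol}\label{deep}
In an irreducible cone $W$ the locus $\{\nu=0\}$ has a component of codimension at most $\nu(W)$.
\end{corol}

\begin{proof}
If $\rho(W)>0$, the locus $\{\rho<\rho(W)\}$ contains the vertex, and its components are cones. Repeated use of Proposition~\ref{purity} gives a cone of codimension at most $\rho(W)$ with $\rho=0$. On a finite cover of it, $P=\prod\big(a_i(z)(w-c_i)-r_i(z)\big)$, where $a_i$ is monic of degree $f_i$, $\deg r_i<f_i$ and $\sum f_i=f$. The conditions $r_i=0$ are $f$ equations, and they hold at the vertex.
\end{proof}

Let $V$ be a component of $M(f,g,\scrd)$ with $f\geq N$, and choose the $c_i$ so that $\aff$ contains a general member. Let $V_\aff$ be the set of members with image in $\aff$ and $R=0$. It is smooth of dimension $f+\nu_0-s$, with tangent spaces $H^0(\omega_C(A-Z))$. Its general members have the properties listed in Lemma~\ref{general}, by the same proof. Let $W(V)$ be the closure of the set of points $(\lambda\cdot u(C),\lambda)$ with $u\in V_\aff$ and $\lambda\in\cc^*$. We call these points the \emph{members} of $W(V)$; their special values are $\lambda\zeta_i$. The cone $W(V)$ has pure dimension
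\begin{equation}\label{dimW}
f+\nu_0-s+1 .
\end{equation}

\subsection{Limits of conormal vectors}
Let $P\in\aff$, and let $Q$ be a set of ordinary nodes of $P$ in $\cc^2$, each lying on a fiber contained in $P$. For $q\in Q$, the critical value of the polynomial near $q$ is a holomorphic function $\tau_q$ on a neighborhood of $P$ in $\aff$. It vanishes where the node persists. Recall that for an irreducible curve in $\aff$ with normalization $C$, adjunction embeds $H^0(\omega_C(A))$ in the tangent space of $\aff$.

\begin{lem}\label{conormal}
For every integer $e\geq0$ there are weights $\kappa_q>0$, $q\in Q$, with the following property. Let $P_n\to P$ be irreducible curves with all $\tau_q(P_n)\neq0$ and with normalizations $C_n$. Let $\xi_n$ be a covector at $P_n$ which annihilates $H^0(\omega_{C_n}(A-E_n))$ for some effective divisor $E_n$ of degree at most $e$. If $\xi_n\to\sum x_q\,d\tau_q$, then the nodes with $|x_q|=\kappa_q$ lie on at most $6e$ fibers.
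\end{lem}

\begin{proof}
The conditions are constructible, so we may replace the sequence by an arc. After a base change the normalizations form a semistable family $\mathscr C$ over a disc, with smooth total space mapping to $\pp^1\times\pp^1$. In the central fiber $C_0$ the two branches at $q\in Q$ are joined by a node or by a chain of contracted rational curves.

We have $H^0(-A)=0$ on every fiber. So the spaces $H^1(-A)=H^0(\omega(A))^*$ form a vector bundle over the disc. The map from $H^0(\omega(A))$ to the tangent space of $\aff$ extends over the center: it is the trace map from $\mathscr C$ to its image. On $C_0$ it takes $d\tau_q$ to a fixed non-zero multiple of the residue at $q$. Thus the covectors define an extension
\[
0\to\scro(-A)\to\scre\to\scro\to0
\]
on $\mathscr C$. Its restriction to $C_0$ is obtained from the split extension by changing the gluing at each $q\in Q$ by a unipotent matrix with entry $x_q$, in a fixed trivialization of $\scro(-A)$ at $q$.

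On a general fiber, Serre duality shows that the section $1$ lifts to a meromorphic section of $\scre$ with at most $e$ poles. Its saturation is a line bundle $\scrl\subset\scre$ of degree at least $-e$ on the fibers, and $\scrl\to\scre$ is non-zero on every component $\Gamma$ of $C_0$. Put $e_\Gamma=-\deg\scrl|_\Gamma$. Call $\Gamma$ \emph{bad} if $\scrl\to\scro$ vanishes on it. In this case $\scrl|_\Gamma$ maps to $\scro(-A)$, so $e_\Gamma\geq A\cdot\Gamma\geq0$. Otherwise $\scrl\to\scro$ has $e_\Gamma$ zeros on $\Gamma$, and $\scrl|_\Gamma$ is spanned by $(\varphi_\Gamma,1)$, where $\varphi_\Gamma$ is a section of $\scro(-A)$ with at most $e_\Gamma$ poles. Since $\sum e_\Gamma\leq e$, at most $e$ of the fibers through $Q$ are bad.

Let $q$ lie on a fiber $\Gamma$ which is not bad. Suppose that $\scrl\to\scro$ vanishes somewhere over $q$. The first such point, counted from $\Gamma$, is a zero on a component which is not bad. So this happens for at most $e$ nodes. At each remaining node $\scrl$ splits the extension along the whole chain. If $\Gamma'$ is the other branch, this gives
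\begin{equation}\label{jump}
x_q=\pm\big(\varphi_\Gamma(q)-\varphi_{\Gamma'}(q)\big).
\end{equation}
The curves $\Gamma,\Gamma'$ in \eqref{jump} are normalized components of $P$ and do not depend on the arc. As $A$ is ample, the collections $(\varphi_\Gamma)$ on them with at most $e$ poles in total form a variety of dimension at most $2e$. So for any $4e+1$ nodes, the absolute values of the right hand sides of \eqref{jump} fill a semialgebraic set of real dimension at most $4e$. Choose $(\kappa_q)$ avoiding these finitely many sets. Then $|x_q|=\kappa_q$ holds for at most $4e$ of the remaining nodes.
\end{proof}

\subsection{Splitting off fibers}
We use the following fact \cite[\S2.1]{LeT}: a covector which vanishes on the tangent cone of a reduced equidimensional analytic set at a point is a limit of conormal covectors at smooth points. If a smooth real function $\Psi$ has a local minimum on such a set, then $\partial\Psi$ vanishes on the tangent cone. So $\partial\Psi$ is such a limit.

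\begin{prop}\label{split}
There is an absolute constant $C_1$ such that for $f\geq C_1N$ every component $V$ of $M(f,g,\scrd)$ either degenerates or equals $V_1^{+1}$ for a component $V_1$ of $M(f-1,g,\scrd)$.
\end{prop}

\begin{proof}
\emph{Step 1. A limit with many fibers.} Let $W$ be a component of $W(V)$. By Corollary~\ref{deep} and \eqref{dimW}, it contains a family of curves $\prod(w-c_i)\prod(z-\eta_j)$ of codimension at most $s$ in the space of parameters $(\eta_1,\dots,\eta_f,\lambda)$. On this family at least $f-s$ of the $\eta_j$ are algebraically independent over $\cc(\lambda)$. So its general point $P^\circ$ contains at least $f-2s$ fibers which are simple and not special. Call them \emph{free}.

Normalize $W$ in the function field of a component of $\cc^*\times V_\aff$ which dominates it, and let $\scrw$ be a small neighborhood of a point over $P^\circ$. Let $Q$ be the set of nodes $q$ on free fibers with $\tau_q\not\equiv0$ on $\scrw$. Cut a general member along the vanishing cycles of $Q$. We get one sphere with holes for each free fiber, and at most $d$ \emph{horizontal pieces}. Each horizontal piece has a bidegree $(d',f')$ and contains a part of $Z$ of some degree $s'$. If a piece violates the inequality
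\begin{equation}\label{heavy}
2d'+2f'\geq s'+4,
\end{equation}
remove an adjacent fiber from the list of free fibers, and its nodes from $Q$. This decreases the sum of the numbers $\max(0,s'+4-2d'-2f')$. After at most $s+2d$ steps all horizontal pieces satisfy \eqref{heavy}, and $f-O(N)$ free fibers remain.

\smallskip
\emph{Step 2. Bounding the other degenerations.} Let $P$ be a general point of a component of $\{\tau_q=0,\ q\in Q\}$ in $\scrw$. The free fibers persist in $P$, and the drops of $\nu$ at them add up to $|Q|$. Write $\nu_0-\nu(P)=|Q|+J$. By \eqref{dimW}, the image of the component in $\aff$ has dimension at least $f+\nu(P)+J-s$. Lemma~\ref{dim} with $k=0$ gives $J\leq s$.

Call a fiber \emph{frozen} if it is special, or if it is not free and $\nu$ drops at it. There are $O(N)$ frozen fibers. Applying Lemma~\ref{dim} to them, we get $\deg R'=O(N)$. Choose a general value $w^*$ of $w$, take small discs around the frozen fibers, and shrink $\scrw$ to a neighborhood of $P$. Over the frozen discs a general member has $O(N)$ critical points of $z$, and at most $J$ points where $w=w^*$.

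\smallskip
\emph{Step 3. Leaves.} Consider the map $H$ on $\scrw$ which assigns to $(P',\lambda)$ the number $\lambda$ and the following data in each frozen disc:
\begin{itemize}
\item the monic polynomial whose roots are the critical values of $z$;
\item the Weierstrass polynomial of $P'(z,w^*)$;
\item the numerator of the polar part of $(P'_w/P')(z,w^*)$.
\end{itemize}
The first polynomial is defined on members, and extends to $\scrw$ by normality. So $H$ is holomorphic. For a general member, the last two data are the positions and the residues of the poles of $1/(w-w^*)$. A \emph{leaf} is the irreducible component of a fiber of $H$ through a general member. Leaves have two properties.

(a) At a general point of a leaf, the tangent space contains $H^0(\omega_C(A-E))$ for an effective divisor $E$ of degree at most $e=O(N)$. Indeed, let $E$ be the sum of $Z$, the ramification divisor of $z$ over the frozen discs, and twice the points over these discs where $w=w^*$. The corresponding sections are tangent to $\lambda\cdot V_\aff$ and are annihilated by $dH$.

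(b) Every point of a leaf is the image of a stable map in the closure of $\lambda\cdot V$ which satisfies the branch conditions, and whose nodes are exactly the $q\in Q$ with $\tau_q=0$. To see this, approach the point by members in the leaf. Over the frozen discs their critical values are fixed. So along a subsequence the coverings of these discs, with their marked points and parameters, are all isomorphic. On this fixed surface the functions $1/(w-w^*)$ have fixed polar parts and are bounded on the boundary, so a subsequence converges. Near the free fibers the curves are nodal. At the other fibers $\nu$ does not drop.

\smallskip
\emph{Step 4. Most free fibers split off in a leaf.} Take the weights of Lemma~\ref{conormal} for $P$, $Q$ and $e$. Choose general members tending to $P$, and let $\Lambda_n\subset\aff$ be the images of their leaves. These are closed analytic subsets of a fixed ball around $P$. For large $n$ and small $\varepsilon>0$ the function
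\[
\Psi_\varepsilon(P')=\sum\nolimits_{q}\kappa_q\sqrt{|\tau_q(P')|^2+\varepsilon^2}+\|P'-P\|^2
\]
attains its minimum on $\Lambda_n$. Let $P_n$ be a limit of minimum points as $\varepsilon\to0$. Then $P_n\to P$. Passing to the limit in $2\partial\Psi_\varepsilon$, we obtain a limit of conormal covectors of $\Lambda_n$ of the form
\[
\sum x_{q,n}\,d\tau_q+O(\|P_n-P\|).
\]
Here $|x_{q,n}|\leq\kappa_q$, with equality whenever $\tau_q(P_n)\neq0$. Pass to a subsequence along which the $x_{q,n}$ converge and the set $\{q:\tau_q(P_n)\neq0\}$ is constant. By (a), Lemma~\ref{conormal} applies to a diagonal sequence of general points of the leaves. So this set lies on at most $6e$ fibers. By (b), the closure of $V$ contains a nodal curve $C^*$ which has $f-O(N)$ fibers among its components. If $C_1$ is large, there are more than $d$ of them.

\smallskip
\emph{Step 5. Conclusion.} The horizontal components of $C^*$ and of its small deformations satisfy \eqref{heavy}. By Lemma~\ref{general}, the deformations with $a$ nodes form a family of dimension at most $\dim V-a$. Each node of $C^*$ persists on a divisor in the closure of $V$. Therefore the general point of that divisor has no other node.

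If the dual graph of $C^*$ has a cycle, we keep a node on it and see that $V$ degenerates. Otherwise the graph is a tree with at most $d$ horizontal vertices, in which no two fibers are adjacent. At most $d-1$ fibers have valency greater than one, so some fiber is attached at a single node. The divisor on which this node persists dominates a component $V_1$ of $M(f-1,g,\scrd)$, and $V=V_1^{+1}$.
\end{proof}

\subsection{Collision of branch points}
By a theorem of Kluitmann \cite{Kl}, the braid group acts transitively on the sequences of transpositions which generate $\sym_m$ and have given length and product. Such sequences exist in every length $\geq2m-2$ of the right parity. Applying this to an orbit of the generated group, we obtain:
\begin{itemize}
\item[(K)] Every sequence of at least $2d$ transpositions in $\sym_d$ is braid equivalent to one which begins with two equal transpositions whose removal does not change the generated group.
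\end{itemize}

Let $\scrh$ be the space of coverings of the $z$-line with special values $\lambda\zeta_i$, $\lambda\in\cc^*$, of the prescribed ramification types, and with labelled simple branch values in $\cc$. Let $\overline\scrh$ be the normalization of its partial compactification by admissible coverings \cite{HM}: when branch values collide, a tree of lines is attached to the $z$-line. It is proper over the space of $\lambda$ and the branch values. Near any point of $\overline\scrh$ one can move the simple branch values and open the nodes of the trees independently. Let $\widetilde W(V)\subset W(V)\times\overline\scrh$ be the closure of the set of general members, with all labellings.

\begin{lem}\label{open}
Let all $l_i=0$ and $f\geq N$. Let $(P,x)\in\widetilde W(V)$, where $P$ is a general point of a subvariety of codimension $O(N)$ in $W(V)$. Call a fiber frozen if it is special or $\nu$ drops at it. Then there is $n=O(N)$ with the following property. For every $x'\in\overline\scrh$ near $x$ there is a point $(P',x'')\in\widetilde W(V^{+n})$ such that
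\begin{itemize}
\item $x''$ coincides with $x'$ over small discs around the frozen fibers;
\item $\rho$ does not drop outside these discs;
\item the horizontal part of $P'$ has degree at least $f-O(N)$ over the $w$-line.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{dimW} and Lemma~\ref{dim} we have $\nu_0-\nu(P)=O(N)$. So there are $O(N)$ frozen fibers, and the divisor $R'$ for these fibers has degree $O(N)$. Let $(C_0,z,w)$ be the stable limit, with the marked points, of a sequence of members tending to $(P,x)$. By \eqref{drop}, the connected subcurves of $C_0$ contracted by $z$ have total arithmetic genus $O(N)$, and $O(N)$ points of $\widetilde C_P$ lie over nodes of $C_0$.

Since $z$ is \'etale away from finitely many fibers, the deformation space of $(C_0,z)$ is a product $\Def_{\rm fr}\times\Def'$. The first factor describes the germs along the frozen fibers. The second is smooth and describes the other critical points. Let $\scrq$ be the space of quasi-maps over this product, with the values $c_i$ over $z=\infty$. The obstructions to smoothness of $\scrq\to\Def_{\rm fr}$ at $w$ lie in $H^1(C_0,\scrn_0)$. Here $\scrn_0$ is the line bundle $w^*T_{\pp^1}(-F_\infty)$, with the poles of $dw/dz$ allowed at the critical points outside the frozen fibers. Its pull-back to $\widetilde C_P$ is $\omega(A-R')$, and on the contracted subcurves it is globally generated.

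We estimate $h^1(\scrn_0)=h^0(\omega_{C_0}\otimes\scrn_0^{-1})$. The dimension of the space of sections vanishing on $\widetilde C_P$ is at most the total genus of the contracted subcurves. The restrictions to $\widetilde C_P$ are sections of $\scro(-A)$ with poles bounded by $R'$ and the nodes. Hence $h^1(\scrn_0)=O(N)$. Passing from $w$ to $w\cdot1_p$ replaces $\scrn_0$ by $\scrn_0(p)$. If $h^1>0$, this lowers $h^1$ for a general point $p$ of a suitable component. So there is a divisor $B$ of degree $n=O(N)$ such that $\scrq\to\Def_{\rm fr}$ is smooth at $w\cdot1_B$.

Take a semistable limit $\widehat C$ of the same sequence which dominates both $C_0$ and the source of $x$. Deform the frozen part of $x$ in $\overline\scrh$, and deform $\widehat C$ along with it. Apart from free parameters, the base $G$ of this deformation is given by one equation $\tau_1\cdots\tau_r=\tau$ for each node, with smoothing parameter $\tau$, which is replaced by a chain. So $G$ is normal, and flat over the frozen part of $\overline\scrh$. Contraction defines a map $G\to\Def_{\rm fr}$.

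The pull-back of $\scrq$ to $G$ is smooth over $G$. It is therefore an irreducible germ, and it maps openly to the frozen part of $\overline\scrh$. It contains the members of our sequence multiplied by divisors tending to $B$. Up to scaling, these are smooth points of the space of quasi-maps lying in the closure of $V^{+n}$. So the whole germ consists of limits of members of $W(V^{+n})$. Its points over $x'$ have the required properties, by semicontinuity of $\rho$ and $v$.
\end{proof}

\begin{thm}\label{local}
There is an absolute constant $C_2$ such that for $f\geq C_2N$ and $g\geq N$ every component of $M(f,g,\scrd)$ degenerates.
\end{thm}

\begin{proof}
We first show: \emph{if all $l_i=0$, $g\geq N$, and $f$ exceeds a large multiple of $N$, then $V^{+n}$ degenerates for some $n=O(N)$.}

As $g\geq N$, a general member has at least $2d$ simple branch values. They are functions on a finite cover of $W(V)$, and they vanish at the vertex. So $2d$ of them vanish on a non-empty locus of codimension at most $2d$. Let $(P,x)\in\widetilde W(V)$ lie over a general point of this locus. Then $x$ has a tree attached at $z=0$. We call the branch values on this tree the \emph{cluster}. It contains at least $2d$ simple values, and $O(N)$ values in all by Lemma~\ref{dim}.

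Let $D\subset\overline\scrh$ be the boundary divisor through $x$ on which the node joining this tree to the $z$-line persists. Restricting the coverings to the tree maps $D$ to an irreducible projective variety $\Sigma$ of admissible coverings, of dimension $O(N)$. Let $n_1$ be given by Lemma~\ref{open}, and put $W_1=W(V^{+n_1})$. Let $I\subset W_1\times\Sigma$ be the image of the part of $\widetilde W(V^{+n_1})$ over $D$. It is a closed subvariety, invariant under scaling, and scaling acts trivially on $\Sigma$.

Apply Lemma~\ref{open} to general points $x'\in D$ near $x$. We obtain points of $I$ over an open subset of $\Sigma$ at which only the branch values of the cluster tend to $0$. Near such a point, and up to finite maps, $I$ is the exceptional divisor of the blow-up of $W_1$ in the ideal generated by the values of the cluster. Hence $I$ has a component of dimension $\dim W_1-1$ which dominates $\Sigma$. Being closed and invariant, this component contains $\{\text{vertex}\}\times\Sigma$. So \emph{every} one of its fibers over $\Sigma$ is non-empty, of codimension $O(N)$ in $W_1$.

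By (K), there is a point $\sigma\in\Sigma$ at which two simple branch values have collided and produced a non-separating node. Let $P_1$ be a general point of the fiber over $\sigma$, and let $(P_1,x_1)\in\widetilde W(V^{+n_1})$ map to $(P_1,\sigma)$. Apply Lemma~\ref{open} again, with $x'$ obtained from $x_1$ by opening all nodes of the trees except the one which separates the two colliding values from the rest. We conclude that $V^{+(n_1+n_2)}$ degenerates, with $n_2=O(N)$.

Now let $\scrd$ be arbitrary, and suppose that $V$ does not degenerate. Repeated use of Proposition~\ref{split} gives $V=V_0^{+m}$, where the degree $f-m$ of $V_0$ is a fixed large multiple of $N$. Replace all $l_i$ by $0$, and let $V'$ be the component of the resulting space which contains a general member $u$ of $V_0$. Put $B_0=\sum l_ip_i$ and $n=m-\deg B_0$. If $C_2$ is large, $(V')^{+n}$ degenerates by the first part.

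Multiply the quasi-maps in the closure of $(V')^{+n}$ by $1_{B_0}$. The products vanish on $B_0$, so they satisfy all the conditions of $\scrd$. They form an irreducible family, which contains the points $u\cdot1_{B+B_0}$ with $\deg B=n$. These are smooth points of the space of quasi-maps, and they lie in the closure of $V_0^{+m}=V$. So the whole family lies in the closure of $V$. Hence $V$ degenerates, a contradiction.
\end{proof}

\section{Severi problem for ruled surfaces}

\subsection{Reduction to the quadric}
We return to $\pr:X\to Y$, and assume that $-K_X\cdot\beta$ is large. The normal bundle of the normalization $C$ of an irreducible nodal curve is $\omega_C(-K_X)$. Its degree exceeds $2g-2$ by $-K_X\cdot\beta$. So $\scrm(X,\beta,g)$ is smooth, and the nodes can be smoothed independently. At a curve of genus $g_1<g$, the closure of $\scrm(X,\beta,g)$ has one smooth branch for each set of $g-g_1$ nodes. As in Lemma~\ref{general}, a general member is in general position with respect to the ruling and to any given curves and points.

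Fix a finite map $\phi:Y\to\pp^1$ and a rational function $w$ on $X$ of degree one on the general fiber. Put $z=\phi\circ\pr$. Let $S\subset Y$ be a finite union of fibers of $\phi$ outside which $\phi$ is unramified and $(\pr,w)$ is an isomorphism onto $(Y\setminus S)\times\pp^1$. We may assume that $0,1\in\phi(S)$, that $\infty\notin\phi(S)$, and that $w\not\equiv\infty$ on each component of a fiber.

There is an integer $l$, depending only on these choices, with the following property. Take an arc transversal to a component $E$ of a fiber over $S$, at a general point. Then any arc with the same projection to $Y$, and with the same function $w$ modulo $t^l$, meets $E$ transversally at the same point. Indeed, the birational map $Y\times\pp^1\dashrightarrow X$ is resolved by finitely many blow-ups. Each of them lowers the order of congruence of the two arcs by at most $m_E$.

Let $C$ be a general member of a component of $\scrm(X,\beta,g)$. The map $(z,w)$ is birational on $C$, since two points of $C$ can be moved independently. It is an immersion away from $S$. Mark all points of $C$ over $S$, and record the expansions of $w$ at them modulo $t^l$. We get a branch datum $\scrd$ of degree $d\deg\phi$, for which we can take $N=c_0d$ with $c_0$ depending only on $X$.

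The degree $f$ of $w$ is the intersection number of $\beta$ with a general level curve of $w$. Twice the class of this curve differs from $-K_X$ by a combination of components $E$ of fibers, and $0\leq\beta\cdot E\leq d$. After enlarging $c_0$ we therefore have
\begin{equation}\label{f}
2f\geq-K_X\cdot\beta-c_0d .
\end{equation}
Note that $\beta$ is determined by $f$ and the numbers $\beta\cdot E$.

\begin{proof}[Proof of Theorem~\ref{main}]
Take $c'(X)\geq c_0$. By \eqref{f} we can choose $c(X)$ so that $f\geq C_2N$. The curve $C$ is a smooth point of a component $V$ of $M(f,g,\scrd)$. Along $V$ the ramification over the special values is fixed, so $z$ continues to factor through $\phi$. By the choice of $l$, the members of $V$ lift to curves of class $\beta$ on $X$ which meet the fibers over $S$ at the same points as $C$. The general lifts belong to the given component of $\scrm(X,\beta,g)$.

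By Theorem~\ref{local} and Lemma~\ref{deg}, a general member of a component of $M(f,g-1,\scrd)$ is a limit of members of $V$. It lifts to $X$ in the same way, and the lift is nodal by Lemma~\ref{general}. So the closure of the given component meets $\scrm(X,\beta,g-1)$. By the description of the local branches, it contains a component of this locus.
\end{proof}

\subsection{Coverings of the base}
Let $Y'$ be a smooth projective curve and $S'\subset Y'$ a finite set. Fix a model covering of degree $m$ of the germ of $Y'$ along $S'$. A \emph{framed covering} is a connected covering $C\to Y'$ of degree $m$ with $b$ simple branch points outside $S'$, together with an identification of its germ along $S'$ with the model. It is \emph{primitive} if $Y'$ is the only intermediate covering unramified outside $S'$. Equivalently, the conjugates of the $b$ transpositions in the monodromy group generate $\sym_m$. The first case of the next lemma is a framed variant of a known statement, compare \cite{KK}.

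\begin{lem}\label{hurwitz}
If $b\geq2m$, or if the model is unramified, then the space of primitive framed coverings is connected or empty.
\end{lem}

\begin{proof}
We may assume $m\geq2$. Let $b\geq2m$. Remove small discs around $S'$, and cut the rest of $Y'$ along a graph into a disc containing the simple branch points. A framed covering is described by one permutation for each edge of the graph, and by $b$ transpositions whose product is determined by these permutations.

By (K) there is a redundant pair of equal transpositions. Carrying the two branch points together along a loop conjugates the pair by any element of the monodromy group, and changes nothing else. By primitivity, such a move can be chosen to merge two orbits of the group generated by the $b$ transpositions. So we can make this group equal to $\sym_m$ without changing the edge permutations.

After that, braiding gives a branch point any prescribed transposition. Moving this point across an edge multiplies the permutation of that edge by an arbitrary transposition. Alternating the two operations, we can bring the edge permutations to any prescribed values, with the $b$ transpositions generating $\sym_m$. Kluitmann's theorem finishes the proof.

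Let the model be unramified. The simply branched coverings of $Y'$ of given degree and genus which are surjective on fundamental groups form a connected space. This is the theorem of Clebsch and Hurwitz for $Y'=\pp^1$, and of Gabai and Kazez \cite{GK} otherwise. If the points of $S'$ are allowed to move, the monodromy on framings is $\prod_{S'}\sym_m$. The monodromy for fixed $S'$ is a normal subgroup. It contains a transposition of each factor, obtained by carrying a branch point around a point of $S'$. So it is the whole group.
\end{proof}

\subsection{Curves of small genus}
Enlarge $c'(X)$ to an integer such that $g\geq c'(X)d$ implies $b\geq2d$. Put $g_1=c'(X)d$ and $g_2=g_1+d$. By \eqref{f} we can enlarge $c(X)$ so that \eqref{cone} implies
\begin{equation}\label{nonspecial}
f\geq2g_2+N+10 .
\end{equation}
A node of a curve of type $(Y',\beta')$ is called \emph{inner} if its two branches have the same image in $Y'$.

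\begin{lem}\label{small}
Theorem 1 holds for $g\leq g_2$. For $g=g_2$, the monodromy of each component acts on the inner nodes of a general member as the full symmetric group.
\end{lem}

\begin{proof}
Fix a decorated covering $C\to Y$ whose simple branch points are outside $S$. At a point $p$ over $S$, the local lifts to $X$ with the given decoration are the local sections of a surface through a given component of its fiber. So the jets $\psi_p$ of $w$ modulo $t^l$ along general such lifts form an irreducible family. For given jets and $L\in\mathsf{Pic}^f(C)$, the pairs $(w_0,w_1)\in H^0(L)^2$ with $w_1\equiv\psi_pw_0$ form a vector space. By \eqref{nonspecial} its dimension is constant, and six further conditions on the values or jets of $w$ are independent. In particular, a general pair has no base points and gives a birational map, of class $\beta$.

Thus over a connected family of decorated coverings the lifts are parameterized by an irreducible variety. This proves (i).

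Now fix a type $(Y',\beta')$, and let $S'\subset Y'$ be the preimage of $S$. The class $\beta'$ prescribes how many points of $C$ meet each component $E'$ of a fiber of $X'$ over $S'$. So it prescribes a model covering along $S'$, with a component $E'$ assigned to each of its points. The decorations of a point which lie over $E'$ are permuted transitively by the rotations of the local parameter. Hence the general curves of this type can be framed so that they induce one and the same decoration of the model. By Lemma~\ref{hurwitz} their decorated coverings are deformation equivalent, which proves (ii).

Let $g=g_2$. Add two moving points to $S'$, and in each of the two new framed fibers require that $w$ take equal values at the first two points. By Lemma~\ref{hurwitz} and the independence of the conditions, the resulting parameter space is irreducible. It dominates the variety of general curves with two ordered inner nodes. So the monodromy is doubly transitive.

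Finally, at two points of one fiber of $C\to Y'$, prescribe $2$-jets of $w$ which agree exactly to first order. By Lemma~\ref{general}, with one more special value, a general such curve has one ordinary tacnode and is otherwise nodal. A displacement of one branch splits the tacnode into two inner nodes, and the local monodromy transposes them. A doubly transitive group containing a transposition is the symmetric group.
\end{proof}

\subsection{Curves of arbitrary genus}

\begin{proof}[Proof of Theorem 1]
By Lemma~\ref{small} we may assume $g>g_2$. Then $b\geq2d$. The type is determined by $\beta$ and the deformation class of the decorated covering. So it is enough to prove (ii).

By Theorem~\ref{main}, a given component is obtained from a general curve of genus $g_1$ by smoothing a set $\mathbf S$ of $g-g_1$ nodes. Smoothing a node adds two equal transpositions to the monodromy. If the node is inner, this preserves the type. Otherwise it replaces $Y'$ by an intermediate covering of smaller degree.

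Smooth the nodes of $\mathbf S$ one at a time, choosing a node which is not inner whenever there is one. After fewer than $d$ steps all remaining nodes of $\mathbf S$ are inner. Stop after $d$ steps. We see that the given component is obtained from a component of genus $g_2$ \emph{of the same type} by smoothing $g-g_2$ inner nodes. By Lemma~\ref{small}, that component is determined by the type, and its monodromy is transitive on the sets of $g-g_2$ inner nodes. So the given component is determined by its type.
\end{proof}

\begin{proof}[Proof of the Corollary]
If the fibers are reduced, then $Y'\to Y$ is unramified. For $h=0$ this gives $Y'=Y$, which proves (i).

In (ii), let $Y'\to Y$ have degree $n$ and put $m=d/n$. The surface $X'$ is minimal ruled. So $\beta'$ is determined by its degree $m$ and by $-K_{X'/Y'}\cdot\beta'=-K_{X/Y}\cdot\beta=\beta^2/d$. Hence the type is just $Y'$. We have $b=0$ if and only if $m=1$. The adjunction formula on $X'$ shows that the number of inner nodes is $\frac12\big((m-1)\beta^2/d-b\big)$. This gives the stated inequality.

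Conversely, for $m\geq2$ there is a primitive covering of $Y'$ with $b=2$: send one standard generator of $\pi_1(Y')$ to the cycle $(1\,2\dots m)$, the others to the identity, and both branch points to $(1\,2)$. For $m=1$ take $C=Y'$. These curves have genus at most $g_2$. By the proof of Lemma~\ref{small}, and by Lemma~\ref{general}, they give nodal curves of class $\beta$ and type $Y'$. Smoothing inner nodes gives all the remaining values of $b$.
\end{proof}

We finish by showing that a condition of the form \eqref{cone} is necessary. The example is an instance of the construction of Lang and Tyomkin \cite{LT}.

\begin{exam}\label{kite}
Let $X$ be the blow-up of $\pp^1\times\pp^1$ at the four points $\{0,\infty\}^2$, ruled by $z$. Its fibers are reduced. For $a\geq2$, let $\beta$ be the class of curves of bidegree $(2a,2a)$ with multiplicity $a$ at the four points. Then $-K_X\cdot\beta=4a=2\,\beta\cdot F$. Irreducible curves of class $\beta$ miss the four $(-2)$-curves, and away from these the divisor of $zw$ is even. So $\sqrt{zw}$ defines an unramified double covering of each such curve.

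The map $(x,y)\mapsto(xy,x/y)$ is the quotient by the involution $\iota(x,y)=(-x,-y)$. It takes general curves of bidegree $(a,a)$ and genus $0$ or $1$ to nodal curves of class $\beta$. On the normalizations of the images of genus $1$ the double covering is trivial. Now take a rational curve $C'$, and smooth a node of its image which comes from a point of $C'\cap\iota(C')$. We get a curve of genus $1$ on whose normalization the double covering is connected. Thus $\scrm(X,\beta,1)$ is reducible for every $a\geq2$, although there is only one type.
\end{exam}

\end{document}
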